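\documentclass[11pt, a4paper]{scrartcl}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}
\usepackage[left=3cm, right=2.5cm, top=2.5cm, bottom=3.5cm]{geometry}

\theoremstyle{plain}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{convention}[theorem]{Convention}

\renewcommand{\phi}{\varphi}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Cbf}{\mathbf{C}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\wt}{wt}

\title{On buildings of Kac-Moody type\\ with $p$-adic residues}
\author{Claude}
\date{Autonomous unpublished manuscript}

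\begin{document}

\maketitle

\section{Introduction}

A thick spherical building is determined by its foundation, that is, by the residues of rank $2$ on one of its chambers. Tits' classification in \cite{Ti74} rests on this fact. He later classified the irreducible affine buildings of rank at least $4$ as well \cite{Ti86a}, and he remarked in \cite{Ti88/89} that a similar rigidity might occur for further types. For $2$-spherical \emph{twin} buildings much is now known. The local-to-global principle was proved under mild conditions in \cite{MR95} and \cite{BM23}, and it can fail over the field with two elements \cite{Bi25}. Bischof, Chosson and M\"uhlherr \cite{BCM21} showed that no condition is needed if one only asks for one half: it is determined by a foundation together with an opposite chamber.

Far less is known about buildings which are not assumed to have a twin. If the diagram has no subdiagram of type $A_3$, $C_3$ or $H_3$, then there are free constructions \cite{Ro86}. At the other extreme lie the connected $3$-spherical diagrams which are neither spherical nor affine, such as $E_{10}$. For these, all thick examples of which we are aware are halves of twin buildings or come from the blueprints of Ronan and Tits \cite{RT87}. In affine type, these two constructions lead to fields of Laurent series and miss a second family, the Bruhat-Tits buildings of $p$-adic groups. Those cannot be twinned (cf.\ \cite{MV09}). It is thus a basic question whether mixed characteristic is an accident of the affine diagrams.

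In this paper we show that it is not. The Bruhat-Tits building of a split simple group of rank at least $2$ over any discretely valued field is a residue of a thick building of any larger crystallographic type. For instance, there is a locally finite building of type $E_{10}$ which contains the building of $E_8(\mathbb{Q}_p)$.

\subsection*{The main result}

Let $A$ be a generalized Cartan matrix indexed by a finite set $S$, let $(W,S)$ be its Weyl group and let $k$ be a field. We denote by $G$ the simply connected split Kac-Moody group of type $A$ over $k$ and by $\Delta_+$ the positive half of its twin building.

Let $J \subseteq S$ have at least three elements and suppose that the submatrix $A_J$ is of untwisted affine type. Thus $A_J$ is the extended Cartan matrix of a finite irreducible root system $\Xi$. For a field $F$ with a discrete valuation we write $\OO$ for the valuation ring, $\pi$ for a uniformizer, and $X(F)$ for the Bruhat-Tits building of the split simple group over $F$ with root system $\Xi$. The $J$-residues of $\Delta_+$ are copies of $X(k((t)))$.

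An \textit{isometry} is a bijection between sets of chambers which preserves the Weyl distance. The \textit{foundation} $E_2(x)$ is the union of the residues of rank at most $2$ on the chamber $x$, and \textit{balls} refer to the gallery distance.

\medskip
\noindent
\textbf{Main result:} Let $F$ be a discretely valued field with residue field $k$. Then there is a thick building $\Delta_F$ of type $(W,S)$ with the following properties.
\begin{enumerate}[label=(\alph*), leftmargin=*]
\item Some $J$-residue of $\Delta_F$ is isometric to $X(F)$.
\item Every $J$-residue of $\Delta_F$ is isometric to $X(F)$ or to $X(k((t)))$, and the latter occurs if $J$ is not a connected component of the diagram. For $J \not\subseteq K \subseteq S$, the $K$-residues of $\Delta_F$ are isometric to those of $\Delta_+$.
\item If $(W,S)$ is $2$-spherical, then all foundations of $\Delta_F$ are isometric to those of $\Delta_+$.
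\item For each $r$ there is an integer $m$, depending only on $A$ and $r$, such that all balls of radius $r$ in $\Delta_F$ are isometric to those in $\Delta_+$ as soon as $\OO/\pi^m\OO$ contains a field.
\end{enumerate}

\noindent
There is no restriction on $k$, and none on the ramification of $F$ in (a)--(c). If $k$ has characteristic $p>0$, the condition in (d) says that $p \in \pi^m \OO$.

\medskip
\noindent
\textbf{Corollary 1:} Let $M$ be a connected Coxeter diagram of finite rank with labels in $\{2,3,4,6,\infty\}$ which properly contains an irreducible affine subdiagram of rank at least $3$, and let $q$ be a prime power. Then there are infinitely many pairwise non-isometric buildings of type $M$ with $q+1$ chambers in each panel, none of which is a half of a twin building or has a chamber-transitive group of isometries.

\medskip
\noindent
\textbf{Corollary 2:} Let $M$ be a Coxeter diagram of finite rank with labels in $\{2,3,4,6,\infty\}$ and let $M_J$ be a subdiagram of type $\widetilde{D}_n$ $(n \geq 4)$ or $\widetilde{E}_n$. Then every thick building of type $M_J$ is a residue of a thick building of type $M$.

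\medskip
\noindent
\textbf{Corollary 3:} Let $A$ be any indecomposable simply laced generalized Cartan matrix and let $k$ have positive characteristic. Then $\Delta_+$ is determined among the buildings of type $(W,S)$ by its balls of some fixed radius if and only if $W$ is finite.

\medskip
\noindent
The construction also gives information about $\Delta_+$ itself. Let $\mathcal{N}$ be the group of continuous $k$-automorphisms $\tau$ of $k((t))$ with $\tau(t) \in t + t^2k[[t]]$; for finite $k$ this is the Nottingham group.

\medskip
\noindent
\textbf{Corollary 4:} The action of $\mathcal{N}$ on the residue $X(k((t)))$ extends to an action on $\Delta_+$. If $k$ is finite, then the closure of the image of $G$ in the isometry group $\Aut(\Delta_+)$ has infinite index, and it is not normal if $J$ is not a connected component of the diagram.

\medskip
\noindent
We add some comments on these statements.

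\smallskip
\noindent
\textbf{1.} By (c) and (d), the twinning cannot be omitted from the theorem of \cite{BCM21} for these diagrams, even if foundations are replaced by large balls. For $J = S$ we have $\Delta_F = X(F)$, and (d) is the familiar phenomenon of close local fields \cite{Kz86}. In type $\widetilde{A}_n$ over finite fields, Corollary 3 is due to de la Salle and Tessera \cite{ST16}.

\smallskip
\noindent
\textbf{2.} The building $\Delta_F$ is locally finite if $k$ is finite. It is different from the building of the Kac-Moody group over $F$, whose panels are projective lines over $F$ and whose $J$-residues are copies of $X(F((t)))$.

\smallskip
\noindent
\textbf{3.} We do not obtain a classification. We do not know whether a building of type $E_{10}$ can have $p$-adic residues and a chamber-transitive group. Our method says nothing about diagrams without affine subdiagrams, such as the compact hyperbolic ones.

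\smallskip
\noindent
\textbf{4.} The proof has three steps. First, we describe $\Delta_+$ by the stabilizers of its spherical residues in a \emph{negative} parabolic subgroup of type $J$; for $J = \emptyset$ this point of view goes back to Tits \cite{Ti86b}. Up to a torus, each stabilizer is a semidirect product of a nilpotent group and a parabolic subgroup of the affine Kac-Moody group of type $A_J$. Secondly, we show that the latter acts on the former through its reduction modulo $t$. This is the main new point (Proposition \ref{Trivial}). As $\OO/\pi\OO = k[[t]]/(t)$, the parahoric subgroups over $F$ can be substituted without changing the local geometry. Thirdly, we assemble a building from the new groups. For this we adapt to groupoids the argument with self-homotopies which is used in \cite{Ti86c} and \cite{RT87}. It is a combinatorial counterpart of the developability of non-positively curved complexes of groups \cite{BH99}.

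\section{Preliminaries}

\begin{convention}
Throughout, $A$, $(W,S)$, $k$, $G$ and $J$ are as in the introduction. That $A_J$ is affine will not be used before Section \ref{SectionTruncations}.
\end{convention}

\subsection*{Coxeter systems}

For $K \subseteq S$ we put $W_K := \langle K \rangle$, and $K$ is \textit{spherical} if $W_K$ is finite. A \textit{braid move} replaces a segment $ss's\cdots$ of a word, of length equal to the order of $ss'$, by the segment $s'ss'\cdots$ of the same length. We need three facts.
\begin{enumerate}[label=(C\arabic*), leftmargin=*]
\item Any two reduced words for $w \in W$ are connected by braid moves. A non-reduced word can be transformed by braid moves into a word with two equal consecutive letters \cite[Theorem 2.33]{AB08}.
\item Consider the graph of reduced words for $w$ and braid moves. Its fundamental group is normally generated by closed paths of two kinds: squares given by two moves in disjoint segments, and closed paths which alter only one segment, whose letters lie in a spherical subset of $S$ (\cite{Ti81}, \cite[(2.17)]{Ro89}).
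\item Let $K \subseteq S$ and let $d$ be the shortest element of $W_JdW_K$. Each element of this double coset has the form $udu'$ with $u \in W_J$, $u' \in W_K$ and $\ell(udu') = \ell(u)+\ell(d)+\ell(u')$. Moreover $W_J \cap dW_Kd^{-1} = W_I$, where $I = J \cap dKd^{-1}$ \cite[Section 2.3.2]{AB08}.
\end{enumerate}

Let $D$ be the set of all $v \in W$ which are shortest in $W_Jv$. Let $\sigma = wW_K$ be a coset which meets $D$; we call $K$ its \textit{type}. By (C3), the shortest element $d$ of $W_J\sigma$ lies in $\sigma$, we have $D \cap W_J\sigma = D \cap \sigma$, and the stabilizer of $\sigma$ in $W_J$ is $W_{I(\sigma)}$, where
\[ I(\sigma) := J \cap dKd^{-1}. \]
Hence $\sigma = W_{I(\sigma)}(\sigma \cap D)$. If $\sigma' \subseteq \sigma$ also meets $D$, then $I(\sigma') \subseteq I(\sigma)$. A \textit{cell} is a coset of spherical type which meets $D$. The elements of $D$ are regarded as the cells of type $\emptyset$.

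\subsection*{Buildings}

We regard a building of type $(W,S)$ as a set $\C$ of chambers with a Weyl distance $\delta$, as in \cite[Definition 5.1]{AB08}. The axioms say that $\delta(x,y) = 1$ precisely for $x=y$, and that for $\delta(x,y) = w$ and $s \in S$ the set $\{ \delta(x,z) \mid \delta(y,z) = s \}$ contains $ws$, lies in $\{w,ws\}$, and equals $\{ws\}$ if $\ell(ws) > \ell(w)$. The $K$-residue of $x$ is denoted by $R_K(x)$. If $f$ is a reduced word for $w$, then $\delta(x,y) = w$ if and only if there is a gallery of type $f$ from $x$ to $y$, and this gallery is unique.

\begin{lemma}\label{Panel}
A map between two buildings of the same type which takes every $s$-panel bijectively onto an $s$-panel, for all $s$, is an isometry.
\end{lemma}
\begin{proof}
The map preserves the types of galleries. It therefore preserves the Weyl distance and is injective. Its image is closed under adjacency, so it is surjective.
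\end{proof}

\begin{lemma}\label{Star}
Let $x,x'$ be chambers of two buildings of type $(W,S)$. Suppose that $\phi_K: R_K(x) \to R_K(x')$ is an isometry for each spherical $K$, and that $\phi_K$ extends $\phi_{K'}$ for $K' \subseteq K$. Then the union of the $\phi_K$ is an isometry.
\end{lemma}
\begin{proof}
Let $y \in R_K(x)$ and $z \in R_{K'}(x)$, and let $p$ be the projection of $y$ onto $R_{K \cap K'}(x)$. Then $\delta(y,p)$ lies in $W_K$ and has no right descent in $K \cap K'$. So it has none in $K'$, and $\delta(y,z) = \delta(y,p)\delta(p,z)$ with additive lengths. The first factor is preserved by $\phi_K$ and the second by $\phi_{K'}$.
\end{proof}

\subsection*{Kac-Moody groups}

Let $\Lambda$ be the root lattice, with basis $(\alpha_s)_{s \in S}$, and let $\Lambda^+$ be the set of its elements with non-negative coefficients. Let $\Phi = \Phi^+ \cup -\Phi^+$ be the set of real roots and let $r_\gamma$ be the reflection associated with $\gamma \in \Phi$. A subscript $K$, as in $\Lambda_K^+$ or $\Phi_K$, restricts to the elements with support in $K$. The support of a real root is connected and is also the support of its coroot. We put
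\[ \Phi(w) := \{ \gamma \in \Phi^+ \mid w^{-1}\gamma \in -\Phi^+ \}. \]

Let $T$ be the standard torus of $G$, let $U_\alpha = \{ x_\alpha(\lambda) \mid \lambda \in k \}$ be the root groups, and let $B_\pm = TU_\pm$ be the standard Borel subgroups. Let $c$ be the chamber of $\Delta_+ = G/B_+$ fixed by $B_+$. For $\sigma = wW_K$ we put $R_\sigma := R_K(wc)$. The following facts can be found in \cite{Ti87}, \cite[Chapter 8]{AB08} and \cite[Chapter 7]{Ma18}; the last one is a consequence of the Levi decomposition \cite[Section 6.2]{Re02}.
\begin{enumerate}[label=(G\arabic*), leftmargin=*]
\item Let $\alpha \neq \beta$ be a \textit{prenilpotent} pair of real roots: some element of $W$ makes both positive and some element makes both negative. Then $[x_\alpha(\lambda),x_\beta(\mu)]$ is a finite product of elements $x_{i\alpha+j\beta}(c_{ij}\lambda^i\mu^j)$, where $i,j \geq 1$, $i\alpha + j\beta \in \Phi$, and the integers $c_{ij}$ do not depend on $\lambda,\mu$.
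\item The stabilizer $N_w$ of $wc$ in $U_-$ is the product of the groups $U_{-\gamma}$ with $\gamma \in \Phi(w)$, in a suitable order and with uniqueness of expression.
\item The chambers $wc$ $(w \in W)$ form a set of representatives for the $U_-$-orbits on $\Delta_+$. If $wc$ and $w'c$ are in the same orbit of $B_-W_JB_-$, then $W_Jw = W_Jw'$.
\item For $K \subseteq S$, the $U_\alpha$ with $\alpha \in \Phi_K$ form a root group datum in the group $G_K$ which they generate. Its torus $T_K$ is generated by the $\alpha_s^\vee(k^\times)$ with $s \in K$, and its positive building is $R_K(c)$. We put $U_K^\pm := \langle U_\alpha \mid \pm\alpha \in \Phi_K^+ \rangle$.
\item If $\gamma \in \Phi^+ \setminus \Phi_K$, then $U_\gamma$ fixes every chamber of $R_K(c)$.
\end{enumerate}
We put $B_J := T_JU_J^+$. For $I \subseteq J$ we let $P_I := B_JW_IB_J$ be the standard parabolic subgroup of $G_J$ of type $I$. It is generated by $T_J$ and the $U_\beta$ with $\beta \in \Phi_J^+ \cup \Phi_I$.

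\section{Atlases}

\subsection*{The building of an atlas}

All groupoids in this section have $D$ as their set of objects. Arrows are composed from left to right, and $v\G$ denotes the set of arrows of $\G$ with source $v$.

An \textit{atlas} is a family of groupoids $\G_K$, one for each spherical $K \subseteq S$, with compatible inclusions $\G_{K'} \subseteq \G_K$ for $K' \subseteq K$, which satisfies the following axiom. Here $\B := \G_\emptyset$ and $\G_s := \G_{\{s\}}$.
\begin{enumerate}[label=(At), leftmargin=*]
\item For each $v \in D$ and each spherical $K$, the set $v\G_K/\B$ is a building of type $(W_K,K)$ in which $g\B$ and $h\B$ lie in the same $s$-panel if and only if $g^{-1}h \in \G_s$.
\end{enumerate}
The \textit{limit} of the atlas is the groupoid $\G$ generated by the $\G_K$, subject to their multiplication tables and to the given inclusions. For groups in place of groupoids, compare the next theorem with \cite{Ti86c}.

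\begin{theorem}\label{Atlas}
Each $\G_K$ embeds in $\G$. For $v \in D$, the set $v\G/\B$ is a building of type $(W,S)$ in which $g\B$ and $h\B$ lie in the same $s$-panel if and only if $g^{-1}h \in \G_s$. For any $K \subseteq S$, the $K$-residue of $1_v\B$ is the building obtained in this way from the $\G_{K'}$ with $K' \subseteq K$.
\end{theorem}
\begin{proof}
For a non-empty word $f = (s_1,\ldots,s_n)$ let $\Z(f)$ be the set of composable sequences $(g_1,\ldots,g_n)$ with $g_i \in \G_{s_i} \setminus \B$, modulo the relations
\[ (\ldots,g_ib,g_{i+1},\ldots) = (\ldots,g_i,bg_{i+1},\ldots) \qquad (b \in \B). \]
For the empty word put $\Z(f) := \B$. The groupoid $\B$ acts on both sides of these sets, and $\Z(ff') = \Z(f) \times_\B \Z(f')$.

Let $K$ be spherical and let $f$ be a reduced word for $w \in W_K$. By (At) and the existence and uniqueness of galleries of type $f$, multiplication is a bijection
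\[ \Z(f) \longrightarrow \bigcup_{v \in D} \{ g \in v\G_K \mid \delta(1_v\B,g\B) = w \}. \tag{$*$} \]
Consequently a braid move $f \to f'$ between arbitrary reduced words defines a bijection $\Z(f) \to \Z(f')$: the segment concerned is replaced by the one of the other type which has the same product in $\G_{\{s,s'\}}$. Along a closed path of the first kind in (C2), the composite of these bijections is clearly the identity. Along one of the second kind it is the identity by $(*)$, because the product of the segment in $\G_K$ does not change. By (C1) and (C2) we may therefore identify the sets $\Z(f)$, for all reduced words $f$ for $w$, with one set $\Z(w)$. Concatenation gives associative bijections
\[ \Z(w) \times_\B \Z(w') \longrightarrow \Z(ww') \quad \text{whenever } \ell(ww') = \ell(w)+\ell(w'). \]

Let $\Z$ be the disjoint union of all $\Z(w)$. For spherical $K$ we identify $\G_K$ with the union of the $\Z(w)$, $w \in W_K$, by means of $(*)$. Let $\Z^K$ be the union of those $\Z(w)$ for which $w$ is shortest in $wW_K$. Then $\Z = \Z^K \times_\B \G_K$, so $\G_K$ acts on $\Z$ from the right. For $K' \subseteq K$ we have $\Z^{K'} = \Z^K \times_\B (\Z^{K'} \cap \G_K)$, and the concatenation $(\Z^{K'} \cap \G_K) \times_\B \G_{K'} \to \G_K$ is multiplication in $\G_K$. So the action of $\G_K$ extends that of $\G_{K'}$, and we obtain an action of $\G$ on $\Z$.

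The multiplication map $\mu: \Z \to \G$ is equivariant, whence $\mu(1_v \cdot g) = g$ for $g \in v\G$. By the definition of the actions, $1_v \cdot \mu(z) = z$ for each $z \in \Z$ with source $v$. Thus $\mu$ is bijective, and we identify $\Z$ with $\G$. In particular $\G_K$ embeds in $\G$.

Put $\delta(g\B,h\B) := w$ if $g^{-1}h \in \Z(w)$. We have $\Z(1) = \B$, the set $\Z(s)$ is closed under inversion, and every object is the source of an element of $\Z(s)$. If $\ell(ws) > \ell(w)$, then $\Z(w)\Z(s) = \Z(ws)$ and $\Z(w)\G_s = \Z(w) \cup \Z(ws)$. These statements give the axioms of a building. The last assertion holds because the sets $\Z(w)$ with $w \in W_K$ only depend on the $\G_{K'}$ with $K' \subseteq K$.
\end{proof}

\subsection*{Systems of groups}

A \textit{system of groups} $\HH$ consists of a group $H_\rho$ for each cell $\rho$ and of compatible inclusions $H_{\rho'} \leq H_\rho$ for $\rho' \subseteq \rho$. For a cell $\rho$ of type $K$ we put
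\[ \Cbf(\HH,\rho) := \{ (v,hH_v) \mid v \in \rho \cap D,\ h \in H_\rho \}. \]
For $s \in K$ we call $(v,hH_v)$ and $(v',h'H_{v'})$ \textit{$s$-adjacent} if $v' \in v\langle s \rangle$ and $h^{-1}h' \in H_{v\langle s \rangle}$. The system is \textit{admissible} if, for each $\rho$, this is the chamber system of a building of type $(W_K,K)$.

Let $\G_K$ be the groupoid whose arrows from $v$ to $v'$ are the triples $(v,h,v')$ with $vW_K = v'W_K$ and $h \in H_{vW_K}$. Then $v\G_K/\B = \Cbf(\HH,vW_K)$. So an admissible system defines an atlas, and hence a building $\Delta(\HH) := 1_W\G/\B$. The \textit{label} of a chamber $x = g\B$ is the target $v$ of $g$. Every $v \in D$ is a label, because $D$ is closed under passing to initial segments of reduced words. Left multiplication by $g$ is an isometry $v\G/\B \to \Delta(\HH)$ taking $1_v\B$ to $x$, and we use it to identify these two chambers.

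\begin{lemma}\label{Comparison}
Let $\HH$ be admissible, let $x \in \Delta(\HH)$ have label $v$, let $K \subseteq S$ and put $\sigma := vW_K$. Suppose that the groups $H_\rho$ with $\rho \subseteq \sigma$ act compatibly by isometries on a building $Y$ of type $(W_K,K)$. For $v' \in \sigma \cap D$ let $y_{v'} \in Y$ be fixed by $H_{v'}$. Suppose that for each $s \in K$ and each cell $\rho \subseteq \sigma$ of type $\{s\}$, the map $(v',hH_{v'}) \mapsto hy_{v'}$ is a bijection from $\Cbf(\HH,\rho)$ onto an $s$-panel. Then
\[ (v,h_1,v_1)(v_1,h_2,v_2)\cdots(v_{n-1},h_n,v_n)\B \longmapsto h_1 \cdots h_ny_{v_n} \]
is an isometry from $R_K(x)$ onto $Y$.
\end{lemma}
\begin{proof}
The map is well defined by the last assertion of Theorem \ref{Atlas} and the universal property of the limit. Now apply Lemma \ref{Panel}.
\end{proof}

\section{A system of groups for the Kac-Moody building}

For $v \in D$ we have $v^{-1}\Phi_J^+ \subseteq \Phi^+$. Hence $\Phi(v) \cap \Phi_J = \emptyset$ and $B_J$ fixes $vc$. Moreover, $c$ is the projection of $vc$ onto $R_J(c)$.

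\begin{lemma}\label{Normalize}
The following hold:
\begin{enumerate}[label=(\roman*), leftmargin=*]
\item For $v \in D$, the group $B_J$ normalizes $N_v$, and $G_J \cap N_v = 1$.
\item For a cell $\rho$, the set $\Phi(\rho) := \bigcup_{w \in \rho} \Phi(w) \setminus \Phi_J$ is invariant under $W_{I(\rho)}$, and it equals $\Phi(v)$ for some $v \in \rho \cap D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\beta \in \Phi_J^+$ and $\gamma \in \Phi(v)$. The roots $\beta$ and $-\gamma$ are made positive by $v^{-1}$ and negative by $r_\beta$. A real root $i\beta - j\gamma$ with $i,j \geq 1$ has a negative coefficient outside $J$ and is made positive by $v^{-1}$, so it lies in $-\Phi(v)$. By (G1), $B_J$ normalizes $N_v$. An element of $G_J \cap N_v$ stabilizes $R_J(c)$ and fixes $vc$. So it fixes $c$ and lies in $U_- \cap B_+ = 1$. This proves (i).

The group $W_{I(\rho)}$ preserves $\rho$ and $\Phi^+ \setminus \Phi_J$, hence also $\Phi(\rho)$. Write the longest element of $\rho$ as $w = uv$ with $u \in W_{I(\rho)}$ and $v \in \rho \cap D$. Then $\Phi(w') \subseteq \Phi(w)$ for all $w' \in \rho$, and $\Phi(w) = \Phi(u) \cup u\Phi(v)$. So $\Phi(\rho) = u\Phi(v)$, and (ii) follows by invariance.
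\end{proof}

For a cell $\rho$ we put $N_\rho := N_v$, with $v$ as in (ii). By the lemma, $P_{I(\rho)}$ normalizes $N_\rho$, and we obtain a subgroup
\[ H_\rho := N_\rho \rtimes P_{I(\rho)} \]
of $G$. From now on $\HH$ denotes the system formed by these groups.

\begin{proposition}\label{KMsystem}
For each cell $\rho$, the map $(v,hH_v) \mapsto hvc$ is an isomorphism of chamber systems $\Cbf(\HH,\rho) \to R_\rho$. In particular $\HH$ is admissible, and $\Delta(\HH)$ is isometric to $\Delta_+$.
\end{proposition}
\begin{proof}
Let $K$ be the type of $\rho$ and put $I := I(\rho)$. Each of $N_\rho$ and $B_J$ fixes a chamber of $R_\rho$, and $W_I$ preserves $\rho$. So $H_\rho$ stabilizes $R_\rho$. We make three observations.

\textit{$(1)$ Each chamber of $R_\rho$ has the form $hvc$ with $h \in H_\rho$ and $v \in \rho \cap D$.} Let $w$ be the longest element of $\rho$. The Bruhat decomposition of $G_K$ gives $R_\rho = (wU_K^+w^{-1})\rho c$. The group $wU_K^+w^{-1}$ is generated by root groups $U_{-\gamma}$ with $\gamma \in \Phi(w) \subseteq \Phi_I \cup \Phi(\rho)$, so it lies in $H_\rho$. Now use $\rho = W_I(\rho \cap D)$.

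\textit{$(2)$ If $v,v' \in D$ and $v'c \in H_\rho vc$, then $v = v'$.} This follows from (G3).

\textit{$(3)$ For $v \in \rho \cap D$, the stabilizer of $vc$ in $H_\rho$ is $H_v$.} Clearly $H_v = N_vB_J$ fixes $vc$. Suppose that $np$ fixes $vc$, where $n \in N_\rho$ and $p \in P_I$. By the Birkhoff decomposition of $G_J$ we have $p \in n'uB_J$ with $n' \in U_J^-$ and $u \in W_J$. Then $vc = nn'uvc$. By (G3) and (G2) we obtain $u = 1$ and $nn' \in N_v$. Hence $n' \in N_\rho \cap G_J = 1$, and $np \in N_vB_J$.

These observations show that the map is well defined and bijective. It preserves $s$-adjacency, since $H_{v\langle s \rangle}$ stabilizes the $s$-panel of $vc$. Conversely, let $hvc$ and $h'v'c$ be $s$-adjacent and put $\rho' := v\langle s \rangle$. By $(1)$ for $\rho'$ and by $(2)$, we have $v' \in \rho'$ and $h^{-1}h'v'c = h''v'c$ for some $h'' \in H_{\rho'}$. By $(3)$ it follows that $h^{-1}h' \in h''H_{v'} \subseteq H_{\rho'}$. The last assertion is Lemma \ref{Comparison} for $K = S$ and $y_v = vc$.
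\end{proof}

\section{Truncations}\label{SectionTruncations}

We now use that $A_J$ is of untwisted affine type. Let $\eta \in \Lambda_J^+$ be its null root; all coefficients of $\eta$ in $J$ are positive. We identify $\Xi$ with $\Phi_{J \setminus \{s_0\}}$, where $s_0$ is the affine node. Then
\[ \Phi_J = \{ a + n\eta \mid a \in \Xi,\ n \in \ZZ \}, \]
and distinct roots $a + n\eta$ and $b + n'\eta$ form a prenilpotent pair unless $b = -a$. As $W_J$ is infinite, we have $I(\rho) \neq J$ for every cell $\rho$.

Write $S = J \sqcup J' \sqcup J^\perp$, where $J'$ consists of the nodes outside $J$ which are joined to $J$ in the diagram. Then $\langle \eta,\alpha_s^\vee \rangle$ is negative for $s \in J'$ and zero otherwise. Thus $\eta$ is antidominant. By \cite[Proposition 3.12]{Ka90}, we have $W\eta \subseteq \Lambda^+$, the only antidominant element of $W\eta$ is $\eta$, and the stabilizer of $\eta$ is $W_J \times W_{J^\perp}$.

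\subsection*{Roots above the null root}

\begin{lemma}\label{Weights}
Let $v \in D$, $\gamma \in \Phi(v)$ and $\nu \in \Lambda_J^+$. Then $\gamma + \eta + \nu$ is not a sum of elements of $\Phi(v)$.
\end{lemma}
\begin{proof}
Suppose first that the support of $\gamma$ meets $J'$. Then $n := -\langle \eta,\gamma^\vee \rangle \geq 1$, and
\[ \gamma + \eta = \left(1-\tfrac{1}{n}\right)\eta + \tfrac{1}{n}\, r_\gamma\eta. \]
Hence $v^{-1}(\gamma+\eta)$ is a non-zero element of $\Lambda^+$. We also have $v^{-1}\nu \in \Lambda^+$. But $v^{-1}$ takes every sum of elements of $\Phi(v)$ into $-\Lambda^+$.

Suppose now that the support of $\gamma$ misses $J'$, and that $\gamma+\eta+\nu$ is such a sum. The support of each summand then misses $J'$. It is connected and not contained in $J$, so it lies in $J^\perp$. This is impossible, since $\gamma+\eta+\nu$ has positive coefficients in $J$.
\end{proof}

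\begin{lemma}\label{Centralize}
Let $v \in D$ and $\beta \in \Phi_J^+$. Then $U_{\eta+\beta}$ centralizes $N_v$. If $\eta - \beta \in \Phi_J^+$, then $[U_\beta,U_{\eta-\beta}]$ centralizes $N_v$.
\end{lemma}
\begin{proof}
By (G2), the elements of $N_v$ are uniquely of the form $\prod_{\gamma \in \Phi(v)} x_{-\gamma}(y_\gamma)$. We give the variable $y_\gamma$ the degree $-\gamma \in \Lambda$. Let $\alpha \in \Phi_J^+$ and give $\lambda$ the degree $\alpha$. The conjugate of this product by $x_\alpha(\lambda)$ is computed, and brought back into the prescribed order, by means of the relations (G1) and the additivity of the $x_{-\gamma}$. These relations are homogeneous. So the $\gamma$-coordinate of the conjugate is given by an integral polynomial in $\lambda$ and $y = (y_{\gamma'})$ which is homogeneous of degree $-\gamma$.

By composing four such maps, we see that conjugation by $[x_\beta(\lambda),x_{\eta-\beta}(\mu)]$ is given by polynomials $f_\gamma(\lambda,\mu,y)$ which are homogeneous of degree $-\gamma$. A monomial $\lambda^i\mu^j\prod y_{\gamma'}^{m_{\gamma'}}$ of $f_\gamma$ satisfies
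\[ \gamma + i\beta + j(\eta-\beta) = \sum m_{\gamma'}\gamma', \]
so $ij = 0$ by Lemma \ref{Weights}. It follows that
\[ f_\gamma(\lambda,\mu,y) = f_\gamma(\lambda,0,y) + f_\gamma(0,\mu,y) - f_\gamma(0,0,y). \]
The commutator is trivial if $\lambda = 0$ or $\mu = 0$, so each of the three terms on the right takes the value $y_\gamma$. This proves the second assertion. For $\alpha = \eta+\beta$, Lemma \ref{Weights} shows that $\lambda$ does not occur in the polynomials at all, which proves the first.
\end{proof}

\subsection*{Parahoric subgroups}

Fix a Chevalley basis $(b_i)$ of the complex simple Lie algebra with root system $\Xi$, consisting of root vectors $e_a$ and the simple coroots. Let $\wt(i) \in \Xi \cup \{0\}$ be the weight of $b_i$. For a field $F$, let $E(F)$ be the matrix group generated by the elements $\xi_a(\lambda) := \exp(\lambda \ad e_a)$, and let $h_a(\lambda) \in E(F)$ be the usual diagonal elements. The integral matrix $\ad e_a$ is non-zero modulo every prime, because $[e_a,e_{-a}] = a^\vee$ is primitive in the coroot lattice.

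Let $F$ be discretely valued with residue field $k$, and let $I \subsetneq J$. Let $Q_I(F)$ be generated by all $h_a(\OO^\times)$ and by the groups $\xi_a(\pi^n\OO)$ with $a+n\eta \in \Phi_J^+ \cup \Phi_I$. These are the proper standard parabolic subgroups of a BN-pair of type $(W_J,J)$ in $E(F)$, and $X(F) = E(F)/Q_\emptyset(F)$ (cf.\ \cite{IM65}, \cite[Section 6.5]{BT72}).

Put $F_0 := k((t))$, with uniformizer $t$. For a suitable choice of signs in the $x_\beta$, the loop realization \cite[Section 7.6]{Ma18} gives a homomorphism
\[ \psi: G_J \to E(F_0), \qquad x_{a+n\eta}(\lambda) \mapsto \xi_a(\lambda t^n). \]
It maps $T_J$ onto $\langle h_a(k^\times) \mid a \in \Xi \rangle$ and $P_I$ into $Q_I(F_0)$, and it induces an isometry $R_J(c) \to X(F_0)$.

Let $n_I(i,j)$ be the least integer $n$ such that $\wt(i) - \wt(j) + n\eta$ has non-negative coefficients at all nodes of $J \setminus I$. Then $n_I(i,i) = 0$ and $n_I(i,j) \leq n_I(i,l) + n_I(l,j)$. Therefore
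\[ \A_I(F) := \{ (g_{ij}) \mid g_{ij} \in \pi^{n_I(i,j)}\OO \} \]
is an $\OO$-algebra, and it contains $Q_I(F)$. For $I' \subseteq I$ we have $0 \leq n_{I'}(i,j) - n_I(i,j) \leq e$, where the constant $e$ only depends on $A_J$.

Over $F_0$ we assign the \textit{weight} $\wt(i)-\wt(j)+n\eta$ to $t^n$ times the $(i,j)$-th matrix unit. Weights add under multiplication. A matrix lies in $t\A_I(F_0)$ if and only if, for each weight $\nu$ occurring in it, $\nu - \eta$ has non-negative coefficients on $J \setminus I$. The weights occurring in $\psi(x_\beta(\lambda)) - 1$ are positive multiples of $\beta$.

\begin{convention}\label{Close}
From now on $F$ is a discretely valued field with residue field $k$, and $Q_I := Q_I(F)$. Let $m \geq 1$ be such that $\OO/\pi^m\OO$ contains a field; the choice $m = 1$ is always possible. Using Cohen's structure theorem, we fix an isomorphism $\iota: \OO/\pi^m\OO \to k[[t]]/(t^m)$ which sends $\pi$ to $t$ and induces the identity on $k$.
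\end{convention}

For $1 \leq l \leq m$ we identify the rings $\A_I(F)/\pi^l\A_I(F)$ and $\A_I(F_0)/t^l\A_I(F_0)$, by letting the $(i,j)$-entry $\pi^{n_I(i,j)}\lambda$ correspond to $t^{n_I(i,j)}\iota(\lambda)$. Both $Q_I$ and, through $\psi$, the group $P_I$ map to the units of this ring. We denote both homomorphisms by $\theta_I^l$ and put $\theta_I := \theta_I^1$.

\begin{lemma}\label{Image}
Let $I' \subseteq I \subsetneq J$ and $1 \leq l \leq m$.
\begin{enumerate}[label=(\roman*), leftmargin=*]
\item We have $\theta_I^l(Q_I) = \theta_I^l(P_I)$.
\item Let $g \in Q_{I'}$ and $p \in P_{I'}$. If $\theta_{I'}^l(g) = \theta_{I'}^l(p)$, then $\theta_I^l(g) = \theta_I^l(p)$. If $l+e \leq m$ and $\theta_I^{l+e}(g) = \theta_I^{l+e}(p)$, then $\theta_{I'}^l(g) = \theta_{I'}^l(p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a positive root $a \in \Xi$ and $\mu \in \pi\OO$ we have
\[ \xi_a(1)\,\xi_{-a}(\mu) = \xi_{-a}\!\left(\tfrac{\mu}{1+\mu}\right) h_a(1+\mu)\, \xi_a\!\left(\tfrac{1}{1+\mu}\right). \]
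So $Q_I$ is generated by the groups $\xi_a(\pi^n\OO)$ in its definition and those $h_a(\lambda)$ for which $\iota(\lambda) \in k^\times$. The latter generate a group with the same image as $T_J$. If $\iota(\lambda) = \sum \lambda_it^i$, then $\xi_a(\pi^n\lambda)$ has the same image as $\prod_i x_{a+(n+i)\eta}(\lambda_i) \in P_I$, and all root elements generating $P_I$ occur in this way. This proves (i). Part (ii) is seen entry by entry from $0 \leq n_{I'} - n_I \leq e$.
\end{proof}

\subsection*{The kernels}

For $I \subsetneq J$ we put
\[ Z := T_J \cap \ker\psi, \qquad C_I := \{ u \in U_J^+ \mid \theta_I(u) = 1 \}. \]
We have $Z \cap C_I = 1$, and $C_{I'} \leq C_I$ for $I' \subseteq I$.

\begin{lemma}\label{Kernel}
The kernel of $\theta_I$ on $Q_I$ lies in $Q_\emptyset$. The kernel of $\theta_I$ on $P_I$ is $ZC_I$, and $C_I$ is normal in $P_I$.
\end{lemma}
\begin{proof}
The product of $Q_\emptyset$ with the first kernel is a standard parabolic subgroup $Q_{I'}$ with $I' \subseteq I$, and it is contained in $\A_\emptyset(F) + \pi\A_I(F)$. Suppose that $s \in I'$ and write $-\alpha_s = a+n\eta$. Then $\xi_a(\pi^n) \in Q_{I'}$ has an entry in $\pi^n\OO^\times$ at a position $(i,j)$ with $\wt(i)-\wt(j) = a$. But $n_I(i,j) = n$ and $n_\emptyset(i,j) = n+1$, a contradiction. So $I' = \emptyset$.

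The same argument shows that the second kernel lies in $B_J$. Let $zu$ belong to it, where $z \in T_J$ and $u \in U_J^+$. The component of weight $0$ of $\psi(zu)$ is $\psi(z)$, and this weight does not occur in $t\A_I(F_0)$. So $z \in Z$ and $u \in C_I$.

Clearly $B_J$ normalizes $C_I$. For $s \in I$, the group $sC_Is^{-1}$ lies in the kernel, and hence in $B_J \cap sU_J^+s^{-1} \leq U_J^+$. So it lies in $C_I$.
\end{proof}

\begin{lemma}\label{Generators}
The group $C_I$ is the normal closure in $U_J^+$ of the groups
\[ U_{\eta+\beta} \quad (\beta \in \Phi_J^+ \cup \Phi_I) \qquad \text{and} \qquad [U_\beta,U_{\eta-\beta}] \quad (\beta,\ \eta-\beta \in \Phi_J^+). \]
\end{lemma}
\begin{proof}
Let $C$ be this normal closure. The groups $U_{\eta+\beta}$ lie in $C_I$ by the description of $t\A_I(F_0)$ in terms of weights. For $x \in U_\beta$ and $x' \in U_{\eta-\beta}$, all weights of $\psi(x)\psi(x') - \psi(x')\psi(x)$ lie in $\eta + \Lambda_J^+$, so $[x,x'] \in C_I$. Thus $C \leq C_I$.

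Let $\Psi$ be the set of those $\beta \in \Phi_J^+$ for which $\beta - \eta \notin \Phi_J^+ \cup \Phi_I$, that is, $\eta - \beta \in \Phi_J^+ \setminus \Phi_I$. It is finite, and the $U_\beta$ with $\beta \in \Psi$ generate $U_J^+$ modulo $C$. Two distinct roots in $\Psi$ either have sum $\eta$ or form a prenilpotent pair. Modulo $C$, the commutator of their root groups therefore lies in the group generated by the root groups of larger height than both. Hence each $u \in U_J^+$ is congruent modulo $C$ to a product $u' = \prod_{\beta \in \Psi} x_\beta(\lambda_\beta)$, ordered by height.

Let $u \in C_I$, so that $u' \in C_I$. Suppose that some $\lambda_\beta$ is non-zero, and choose such a root $\beta = a+n\eta$ of least height. The component of weight $\beta$ of $\psi(u')$ is $\lambda_\beta t^n \ad e_a \neq 0$. But $\beta - \eta$ has a negative coefficient on $J \setminus I$, so this weight does not occur in $t\A_I(F_0)$. This contradiction shows that $u \in C$.
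\end{proof}

\begin{proposition}\label{Trivial}
The following hold:
\begin{enumerate}[label=(\roman*), leftmargin=*]
\item For each cell $\rho$, the group $C_{I(\rho)}$ centralizes $N_\rho$. In particular it is normal in $H_\rho$.
\item If $\sigma$ is a coset of arbitrary type which meets $D$ and $I(\sigma) \neq J$, then $C_{I(\sigma)}$ fixes every chamber of $R_\sigma$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $I := I(\rho)$. The centralizer of $N_\rho$ in $P_I$ is normal in $P_I$. By Lemma \ref{Centralize} it contains all groups listed in Lemma \ref{Generators}, except possibly the $U_{\eta-\beta}$ with $\beta \in \Phi_I^+$. But such a group is conjugate to $U_{\eta+\beta}$ under $r_\beta \in W_I$. This proves (i).

Now put $I := I(\sigma)$ and write $\sigma = dW_K$ with $d$ shortest. The group $U_J^+$ fixes $dc$, so it acts on $R_\sigma$. If $\beta \in \Phi_J^+ \setminus \Phi_I$, then $r_\beta \notin W_I = W_J \cap dW_Kd^{-1}$, whence $d^{-1}\beta \in \Phi^+ \setminus \Phi_K$. By (G5), $U_\beta$ acts trivially on $R_\sigma$. None of the roots $\eta+\beta$ in Lemma \ref{Generators} lies in $\Phi_I$, and $\beta$ and $\eta-\beta$ never both lie in $\Phi_I$. This proves (ii).
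\end{proof}

\section{Constructing a building}

For $I \subsetneq J$ we define
\[ L_I := \{ (g,pC_I) \in Q_I \times P_I/C_I \mid \theta_I(g) = \theta_I(p) \}. \]
By Lemma \ref{Image}(i) this group projects onto both factors. By Lemma \ref{Kernel} the kernel of the first projection is a copy of $Z$. For $I' \subseteq I$, Lemma \ref{Image}(ii) gives a homomorphism
\[ L_{I'} \to L_I, \qquad (g,pC_{I'}) \mapsto (g,pC_I). \]
It is the identity on $Z$ and induces the inclusion $Q_{I'} \leq Q_I$. So it is injective, and we treat it as an inclusion.

\begin{lemma}\label{Preimage}
For $I' \subseteq I$, the preimage of $P_{I'}/C_I$ in $L_I$ is $L_{I'}$.
\end{lemma}
\begin{proof}
As $L_{I'}$ maps onto $P_{I'}/C_I$, it suffices to show that $L_\emptyset$ contains each element $(g,C_I)$ of $L_I$. Here $\theta_I(g) = 1$, so $g \in Q_\emptyset$ by Lemma \ref{Kernel}. Choose $p \in B_J$ with $\theta_\emptyset(p) = \theta_\emptyset(g)$. Then $\theta_I(p) = 1$, so $p \in ZC_I$. After multiplying $p$ by an element of $Z$, we have $p \in C_I$. Now $(g,pC_\emptyset) \in L_\emptyset$ is mapped to $(g,C_I)$.
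\end{proof}

Let $\rho$ be a cell and $I = I(\rho)$. By Proposition \ref{Trivial}(i), the group $L_I$ acts on $N_\rho$ through $P_I/C_I$. We put
\[ H'_\rho := N_\rho \rtimes L_{I(\rho)}. \]
All these actions come from conjugation in $G$. For $\rho' \subseteq \rho$, the inclusions of the two factors therefore define an inclusion $H'_{\rho'} \leq H'_\rho$. We obtain a system of groups $\HH'$, together with surjections
\[ H'_\rho \to H_\rho/C_{I(\rho)}, \qquad h \mapsto \overline{h}. \]

\begin{proposition}\label{Admissible}
For each cell $\rho$, the map $(v,hH'_v) \mapsto \overline{h}vc$ is an isomorphism of chamber systems $\Cbf(\HH',\rho) \to R_\rho$. These maps are compatible with inclusions of cells. In particular $\HH'$ is admissible.
\end{proposition}
\begin{proof}
Put $I := I(\rho)$. For each cell $\rho' \subseteq \rho$ we have $C_I \leq B_J \leq H_{\rho'}$. By Lemma \ref{Preimage}, the preimage of $H_{\rho'}/C_I$ in $H'_\rho$ is $H'_{\rho'}$. So $h \mapsto \overline{h}$ induces an isomorphism $\Cbf(\HH',\rho) \to \Cbf(\HH,\rho)$, and Proposition \ref{KMsystem} applies. For $h = n(g,pC_I)$ we have $\overline{h}vc = npvc$, which shows the compatibility.
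\end{proof}

We can now define
\[ \Delta_F := \Delta(\HH'). \]
This is a building of type $(W,S)$. Its panels are in bijection with panels of $\Delta_+$, so it is thick. We write $\G'_K$, $\B'$ and $\G'$ for the groupoids of $\HH'$, and $\G_K$, $\B$ and $\G$ for those of $\HH$.

\subsection*{Residues}

\begin{proposition}\label{Residues}
Let $x \in \Delta_F$ have label $v$, let $K \subseteq S$ and let $d$ be the shortest element of $\sigma := vW_K$.
\begin{enumerate}[label=(\roman*), leftmargin=*]
\item If $I(\sigma) \neq J$, then $R_K(x)$ is isometric to the residue $R_\sigma$ of $\Delta_+$.
\item If $I(\sigma) = J$, then $d \in W_{J^\perp}$ and $J \subseteq K$. If in addition $K = J$, then $R_K(x)$ is isometric to $X(F)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that $I(\sigma) \neq J$ and let $\rho \subseteq \sigma$ be a cell. The group $H_\rho$ stabilizes $R_\rho$ and hence $R_\sigma$. By Proposition \ref{Trivial}(ii), its subgroup $C_{I(\rho)} \leq C_{I(\sigma)}$ acts trivially on $R_\sigma$. So $H'_\rho$ acts on $R_\sigma$ through $h \mapsto \overline{h}$, and these actions are compatible. By Proposition \ref{Admissible} we may apply Lemma \ref{Comparison} with $y_{v'} = v'c$. This proves (i).

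Suppose that $I(\sigma) = J$. Then $d^{-1}Jd \subseteq K$, and $d^{-1}$ takes the roots $\alpha_s$ with $s \in J$ to simple roots. So $d^{-1}\eta \in \Lambda^+$ has support $d^{-1}Jd$ and vanishes on the simple coroots in its support. It is therefore antidominant, whence $d^{-1}\eta = \eta$ and $d \in W_J \times W_{J^\perp}$. As $d \in D$, we obtain $d \in W_{J^\perp}$, and $J = d^{-1}Jd \subseteq K$.

If $K = J$, then $\sigma = W_Jd$ meets $D$ only in $d$. The cells in $\sigma$ are the cosets $\rho = dW_I$ with $I \subsetneq J$, and $H'_\rho = N_d \rtimes L_I$. We let this group act on $X(F)$ through its quotient $Q_I$. As $H'_\rho/H'_d = L_I/L_\emptyset = Q_I/Q_\emptyset$, Lemma \ref{Comparison} applies again.
\end{proof}

\subsection*{Balls}

Let $\rho$ be a cell, $I = I(\rho)$ and $1 \leq l \leq m$. We consider the subgroup
\[ Y_\rho^l := \{ (n(g,pC_I),\, np) \mid n \in N_\rho,\ g \in Q_I,\ p \in P_I,\ \theta_I^l(g) = \theta_I^l(p) \} \]
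of $H'_\rho \times H_\rho$. These subgroups decrease as $l$ grows.

\begin{lemma}\label{Congruence}
Let $\rho' \subseteq \rho$ be cells.
\begin{enumerate}[label=(\roman*), leftmargin=*]
\item The group $Y_\rho^l$ projects onto $H'_\rho$ and onto $H_\rho$, and it contains $Y_{\rho'}^l$.
\item Let $(h',h) \in Y_\rho^l$. Then $h' \in H'_{\rho'}$ if and only if $h \in H_{\rho'}$. If this holds and $l > e$, then $(h',h) \in Y_{\rho'}^{l-e}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Given $(g,pC_I) \in L_I$, choose $p_1 \in P_I$ with $\theta_I^l(p_1) = \theta_I^l(g)$. Then $p_1 \in pZC_I$, and after multiplying $p_1$ by an element of $Z$ we have $p_1C_I = pC_I$. So the first projection is surjective. The rest of (i) follows from Lemma \ref{Image}. The equivalence in (ii) follows from Lemma \ref{Preimage}, and the last claim from Lemma \ref{Image}(ii).
\end{proof}

We say that $(v,h',v') \in \G'_K$ and $(v,h,v') \in \G_K$ are \textit{$l$-congruent in type $K$} if $(h',h) \in Y_{vW_K}^l$. This relation is compatible with products and inverses. Two composable sequences $(g'_1,\ldots,g'_n)$ and $(g_1,\ldots,g_n)$ are \textit{$l$-congruent} if there are $s_i \in S$ such that $g'_i$ and $g_i$ are $l$-congruent in type $\{s_i\}$ for all $i$. For an arrow $g$ of $\G$ or $\G'$, let $w(g) \in W$ be defined by $g \in \Z(w(g))$, in the notation of the proof of Theorem \ref{Atlas}.

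\begin{lemma}\label{Words}
Put $l_1 := 1$ and $l_n := l_{n-1} + e\vert S \vert^n$. If $l_n \leq m$ and the sequences $(g'_1,\ldots,g'_n)$ and $(g_1,\ldots,g_n)$ are $l_n$-congruent, then $w(g'_1 \cdots g'_n) = w(g_1 \cdots g_n)$.
\end{lemma}
\begin{proof}
By Lemma \ref{Congruence}(ii), we have $g'_i \in \B'$ if and only if $g_i \in \B$. This settles the case $n = 1$, and we proceed by induction. If some $g_i$ lies in $\B$, then $g'_i$ and $g_i$ are $(l_n-e)$-congruent in type $\emptyset$. We absorb them into a neighbouring term and apply induction. So assume that no $g_i$ lies in $\B$. If $(s_1,\ldots,s_n)$ is reduced, then both sides equal $s_1 \cdots s_n$.

Otherwise, by (C1), fewer than $\vert S \vert^n$ braid moves lead to a word with two equal consecutive letters. We claim that each move can be carried out on both sequences, without changing their products, at the cost of lowering the level of congruence by $e$. Indeed, suppose that the current level is $l$ and that the move involves $s$ and $s'$. The products $g'$ and $g$ of the two segments are $l$-congruent in type $\{s,s'\}$. Factorize $g'$ according to the new word. By Lemma \ref{Congruence}(i), we can choose $l$-congruent partners for all factors but the last. Define the last partner by requiring the product to be $g$. It is $l$-congruent to the last factor of $g'$ in type $\{s,s'\}$. By Lemma \ref{Congruence}(ii), it lies in the required groupoid $\G_s$ or $\G_{s'}$, and the two are $(l-e)$-congruent in that type. This proves the claim.

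After these moves we multiply the two consecutive terms of equal type and apply induction.
\end{proof}

\subsection*{Proof of the main theorem}

\begin{theorem}\label{Main}
The building $\Delta_F$ has the properties \textup{(a)--(d)} stated in the introduction.
\end{theorem}
\begin{proof}
We have $I(W_J) = J$, so (a) is Proposition \ref{Residues}(ii) for $v = 1_W$.

If $J$ is not a connected component of the diagram, choose $s \in J'$. Then $s \in D$ is the shortest element of $sW_J$ and $s \notin W_{J^\perp}$. By Proposition \ref{Residues} we have $I(sW_J) \neq J$, and the $J$-residue of a chamber with label $s$ is isometric to $X(F_0)$. The remaining assertions of (b) are immediate from the same proposition.

Let $x \in \Delta_F$ have label $v$. Proposition \ref{Admissible} provides compatible isometries $R_K(x) \to R_K(vc)$ for all spherical $K$. So (c) follows from Lemma \ref{Star}.

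For (d) let $r \geq 1$ and suppose that we may take $m = l_{2r}$ in Convention \ref{Close}. We compare the ball of radius $r$ about $x = 1_v\B'$ with the ball of radius $r$ about $1_v\B$ in $v\G/\B$; the latter building is isometric to $\Delta_+$ by Proposition \ref{KMsystem}. Call two chambers of these balls \textit{related} if they can be written as $g'_1 \cdots g'_r\B'$ and $g_1 \cdots g_r\B$ with $m$-congruent sequences. By Lemma \ref{Congruence}(i), each chamber of either ball is related to a chamber of the other. Given two related pairs, we concatenate the inverses of the sequences for the first pair with the sequences for the second. Lemma \ref{Words} then shows that the two Weyl distances agree. In particular the relation is the graph of a bijection, and this bijection is an isometry.
\end{proof}

\section{Consequences}

We shall use that $X(F)$ determines the completion of $F$ up to isomorphism. Indeed, its building at infinity is the spherical building of the split group with root system $\Xi$ over this completion, and $\Xi$ has rank at least $2$ (cf.\ \cite{Ti74}, \cite{Ti86a}, \cite{We09}).

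We also need the main result of \cite{BCM21}. It concerns two thick twin buildings of the same $2$-spherical type of rank at least $3$, and pairs $(c_+,c_-)$ and $(c'_+,c'_-)$ of opposite chambers in them. It asserts that every isometry $E_2(c_+) \cup \{c_-\} \to E_2(c'_+) \cup \{c'_-\}$ can be extended to an isometry $\C_+ \cup E_2(c_-) \to \C'_+ \cup E_2(c'_-)$. Here isometries also preserve the signs and the codistance $\delta_*$.

\begin{lemma}\label{Half}
In a half of a thick twin building of type $(W,S)$, all $J$-residues are isometric.
\end{lemma}
\begin{proof}
It suffices to consider $R = R_J(x)$ and $R' = R_J(x')$, where $\delta(x,x') = s \in S \setminus J$. By thickness there is a chamber $y$ opposite both $x$ and $x'$. Put $R_- := R_J(y)$. Then $(R,R_-)$ and $(R',R_-)$ are thick twin buildings of type $(W_J,J)$, and we take foundations inside them. For $z \in R_-$, the elements $\delta_*(z,x)$ and $\delta_*(z,x')$ lie in $W_J$ and differ at most by a factor $s$, so they are equal. Thus the identity on $E_2(y)$, together with $x \mapsto x'$, is an isometry. By \cite{BCM21}, with the signs interchanged, there is an isometry $E_2(x) \cup \{y\} \to E_2(x') \cup \{y\}$. A second application gives an isometry $R \to R'$.
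\end{proof}

For the diagrams in Corollaries 1 and 2, we choose $A$ such that its Coxeter diagram is $M$ and such that $A_J$ is untwisted on the given affine subdiagram. This is possible because the entries of $A$ can be chosen separately for each edge.

\begin{proof}[Proof of Corollary 1]
Let $k = \mathbb{F}_q$ and let $F$ run through the $p$-adic fields with residue field $k$. There are infinitely many of these up to isomorphism. By (a) and (b), the $J$-residues of $\Delta_F$ fall into exactly two isometry classes, those of $X(F)$ and of $X(F_0)$. So $\Delta_F$ determines $F$ and has no chamber-transitive group of isometries. By Lemma \ref{Half} it is not a half of a twin building.
\end{proof}

\begin{proof}[Proof of Corollary 2]
By \cite{Ti86a} (see also \cite{We09}), each thick building of type $\widetilde{D}_n$ or $\widetilde{E}_n$ is isometric to $X(F)$ for a complete discretely valued field $F$. Apply (a), taking for $k$ its residue field.
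\end{proof}

\begin{proof}[Proof of Corollary 3]
If $W$ is finite, then every building of type $(W,S)$ is a ball of fixed radius. Otherwise the diagram has a subdiagram $J$ of type $\widetilde{A}_n$ $(n \geq 2)$, $\widetilde{D}_n$ or $\widetilde{E}_n$. Let $p$ be the characteristic of $k$. For each $m$ there is a discretely valued field $F$ of characteristic $0$ with residue field $k$ and $p \in \pi^m\OO$: adjoin an $m$-th root of $p$ to the field of fractions of a Cohen ring of $k$. By (d), the balls of a given radius in $\Delta_F$ are isometric to those of $\Delta_+$ if $m$ is large. By (a), the two buildings are not isometric.
\end{proof}

\begin{proof}[Proof of Corollary 4]
Take $F = F_0$ and $\pi = t$. The homomorphisms $H_\rho \to H'_\rho$ given by $np \mapsto n(\psi(p),pC_{I(\rho)})$ are compatible with inclusions. By Propositions \ref{KMsystem} and \ref{Admissible} they induce bijections $\Cbf(\HH,\rho) \to \Cbf(\HH',\rho)$. By Lemma \ref{Panel} they identify $\Delta_+$ with $\Delta_{F_0}$. The isometry from $R := R_J(c)$ onto $X(F_0)$ in Proposition \ref{Residues}(ii) is then the one induced by $\psi$.

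An element $\tau \in \mathcal{N}$ acts on $E(F_0)$ entry by entry. It preserves each $Q_I$, and $\theta_I \circ \tau = \theta_I$. So
\[ n(g,pC_I) \mapsto n(\tau(g),pC_I) \]
defines an action of $\mathcal{N}$ on the system $\HH'$, and hence on $\Delta_+$. On $R$ it is the natural action.

Now let $k$ be finite and let $\overline{G}$ be the closure in question. Let $\Gamma \leq \Aut(X(F_0))$ be generated by the $F_0$-points of the adjoint group and by the substitutions $t \mapsto \lambda t$ with $\lambda \in k^\times$. This group is closed, and $\Gamma \cap \mathcal{N} = 1$, since no non-trivial field automorphism acts on $X(F_0)$ as an element of the adjoint group. The stabilizer of $R$ in $G$ acts on $R$ through $TG_J$ by (G5), and thus by elements of $\Gamma$. It is dense in the stabilizer of $R$ in $\overline{G}$, so the latter also acts by elements of $\Gamma$. Hence $\overline{G} \cap \mathcal{N} = 1$, and $\overline{G}$ has infinite index.

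Finally, suppose that there is a node $s \in J'$, and put $R' := R_J(sc)$. Let $1 \neq \tau \in \mathcal{N}$. It fixes $sc$ and commutes with the maps $h \mapsto \overline{h}$, acting trivially on their images. So the isometry of Proposition \ref{Residues}(i) on $R'$ is invariant under $\tau$, which means that $\tau$ fixes $R'$ pointwise. Choose $g \in G$ with $gR = R'$. Then $g^{-1}\tau^{-1}g\tau$ stabilizes $R$ and acts on it as $\tau$. It does not lie in $\overline{G}$, so $\tau$ does not normalize $\overline{G}$.
\end{proof}

\end{document}
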